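\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{$PD_4$-complexes and symmetric Poincar\'e complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare $PD_4$-complexes with arbitrary fundamental group $\pi$ with their chain-level intersection pairings. There is one obstruction to realizing such a pairing, in $H_5(\pi;\F)$, and the realizations form one orbit of an action of $H_6(\pi;\F)$. If $\pi$ is torsion free and satisfies the Farrell--Jones Conjecture then the obstruction vanishes, the action is free, and each orbit contains at most one manifold homotopy type. Thus closed 4-manifolds with such groups are classified up to homotopy equivalence by their symmetric Poincar\'e complexes, while $PD_4$-complexes are so classified if and only if $H_6(\pi;\F)=0$.
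\end{abstract}

\keywords{assembly map, intersection pairing, $PD_4$-complex, symmetric Poincar\'e complex, Whitehead functor}

\subjclass{57P10}

\maketitle

By work of Whitehead and Milnor, simply connected $PD_4$-complexes correspond to unimodular symmetric pairings. It is a long-standing problem to extend this classification to all fundamental groups. Hambleton and Kreck \cite{HK} and Baues and Bleile \cite{BB} showed that a $PD_4$-complex $X$ is determined by its Postnikov 2-stage, its orientation character and the image of its fundamental class. The difficulty is to express this class in terms of intersections. This has been done for particular families of groups, including certain finite groups \cite{HK}, 2-dimensional groups under further hypotheses \cite{HKT, Hi}, many 3-manifold groups \cite{HKPR} and the groups $\Z/p\rtimes\Z$ \cite{Pa}.

For general $\pi=\pi_1(X)$ the natural form of the intersection pairing is the symmetric Poincar\'e complex of Mishchenko and Ranicki \cite{Ra80}, which is a hermitean pairing on the chain complex of $\wt X$. Baues and Bleile drew attention to two questions: which algebraic Poincar\'e complexes are realizable, and do they determine the homotopy type? They showed that chain complexes with a homotopy commutative diagonal classify up to 2-torsion, and completely if $\pi$ is finite of odd order. For other groups they added a $\beta$-invariant, defined through Peiffer commutators.

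We shall answer these questions in terms of the homology of $\pi$. We use a refinement $\sigma(X)$ of the symmetric Poincar\'e complex, which coincides with it if $\pi$ has no element of order 2. Call an algebraic complex \emph{admissible} if it satisfies the evident necessary conditions: $H_0\cong\Z$, $H_1=0$ and the Wu class $v_0$ is $1$. The first main result is Theorem \ref{general}, which holds for every finitely presentable group and every orientation character. It asserts that \emph{an admissible complex is realizable if and only if a class in $H_5(\pi;\F)$ vanishes, and its realizations then form a single orbit of an action of $H_6(\pi;\F)$.} In particular, $\sigma$ is a bijection whenever $c.d.\pi\leq4$.

The second main result is Theorem \ref{main}. It applies if the assembly map for the $L$-theory of $\F[\pi]$ is injective, and so to torsion free groups which are hyperbolic, CAT(0), virtually solvable or lattices in Lie groups. For such groups \emph{every admissible complex is realizable, its realizations are in bijection with $H_6(\pi;\F)$, and at most one of them is the homotopy type of a closed manifold.} Hence two closed 4-manifolds with such a group are homotopy equivalent if and only if their symmetric Poincar\'e complexes are equivalent. There is no restriction on the dimension of $\pi$, its number of ends, orientability or $v_2$. The corresponding assertion for $PD_4$-complexes is false when $\pi=\Z^6$.

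The paper is organized as follows. Sections 1 and 2 are algebraic, and compute the low-dimensional homology of an Eilenberg--Mac\,Lane fibration by means of the derived Whitehead functor. Theorem \ref{general} is proven in \S3. In \S4 we relate the obstructions to the assembly map, and in \S5 we deduce Theorem \ref{main}. In \S6 we return to the invariants proposed in \cite{Hi}, namely the quadratic 2-type and the Stiefel--Whitney classes. We give two situations in which they determine $\sigma(X)$, and show that they do not classify smooth 4-manifolds with torsion free fundamental group in general. The final section lists what remains open.

Several of the ideas have earlier sources. The uniqueness argument in \S3 follows \cite{HK}, and variation of the top cell is used for realization in \cite{HK, Hi, Pa}. The link between Whitehead's functor and hermitean pairings on projective modules is from \S2 of \cite{Hi}. Our refinement $\sigma$ is a connective version of the visible symmetric structure of Weiss \cite{We92}. Lemma \ref{boundary} adapts his chain bundle method \cite{We85}, and is closely related to the description of normal $L$-theory by Harpaz, Nikolaus and Shah (see \cite{DMP}).

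\section{the derived whitehead functor}

Let $\pi$ be a finitely presentable group and $w:\pi\to\{\pm1\}$ a homomorphism. Let $k$ be $\Z$ or $\F$, and give $\Lambda=k[\pi]$ the involution $\bar g=w(g)g^{-1}$. Complexes are taken in the derived $\infty$-category, so that fibres, colimits and tensor products are derived. We view $n$-cycles of a complex as points of a space, and speak of homotopies between them. A $\Lambda$-complex $C$ is \emph{perfect} if it is equivalent to a finite complex of finitely generated projective modules. Write $C^{n-*}$ for its conjugate dual, shifted by $n$, and let
\[
C_\pi=k^w\otimes_\Lambda C,\qquad H_n(\pi;C)=H_n(C_\pi),\qquad C/2=C\otimes_k\F.
\]
The chain complex of a space $Z$ with coefficients $k$ is $C(Z)$.

If $A$ is a free $k$-module let $\Gamma(A)\subset A\otimes A$ be the module of symmetric tensors. It is generated by the elements $\gamma(a)=a\otimes a$, and is Whitehead's functor if $k=\Z$. There is a natural homomorphism $F:\Gamma(A)\to A/2$ with $F(\gamma(a))=a$. These constructions extend to connective complexes by applying them degreewise to free simplicial modules \cite{DP}. They then extend to all complexes, in a unique way if we ask that $\Gamma$ be quadratic (2-excisive) and commute with filtered colimits. (See \S4.2 of \cite{C1}.)

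If $C$ is a $\Lambda$-complex then $\pi$ acts diagonally on $\Gamma(C)$, and we set $Q(C)=\Gamma(C)_\pi$. There is a natural map
\[
Q(C)\to(C\otimes_\Lambda C)^{h\Z/2},
\]
and the $n$th homology of the target is Ranicki's group $Q^n(C)$ of symmetric structures. Thus if $C$ is perfect a class $\varphi\in H_nQ(C)$ determines a map $\varphi_0:C^{n-*}\to C$. We say that $(C,\varphi)$ is \emph{Poincar\'e} if $\varphi_0$ is an equivalence.

\begin{lemma}\label{sym}
Suppose that $k=\Z$ and $\pi$ has no element of order $2$. If $C$ is a finite complex of finitely generated projective modules in degrees $\leq4$ then $H_4Q(C)\cong Q^4(C)$.
\end{lemma}

\begin{proof}
The natural map is an equivalence on cross effects, so its cofibre is an exact functor of $C$. The module $\Gamma(\Lambda)$ is free, with basis $\gamma(1)$ and one element $1\otimes g+g\otimes1$ for each pair $\{g,g^{-1}\}$ with $g\neq1$. Hence $Q(\Lambda)$ is the group of hermitean elements of $\Lambda$, in degree 0. As a $\Z[\Z/2]$-module $\Lambda$ is the sum of $\Z$ and a free module, so $H^1(\Z/2;\Lambda)=0$. Therefore the cofibre has homology only in degrees $\leq-2$ when $C=\Lambda$, and only in degrees $\leq2$ in general.
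\end{proof}

\section{augmentations and eilenberg--mac\,lane spaces}

An \emph{augmented complex} is a complex $V$ with a map $\varepsilon:V\to k$, which may be zero. Let $\iota:\Gamma(V)\to V$ be induced by $1\otimes\varepsilon$, and let
\[
\theta=F-\iota:\Gamma(V)\to V/2,\qquad N(V)=\mathrm{fibre}(\theta).
\]
On free modules $\theta(\gamma(a))=(1-\varepsilon(a))a$. When $V=k$ and $\varepsilon=id$ this is the zero homomorphism, so $N(k)=k\oplus\F[-1]$ canonically. Define
\[
\omega:N(V)\xrightarrow{\ \varepsilon_*\ }N(k)\to\F[-1],\qquad P(V)=\mathrm{fibre}(\omega).
\]
These constructions are compatible with reduction from $\Z$ to $\F$.

If $Z$ is a space then $C(Z)\otimes V$ is the colimit of the constant diagram on $Z$ with value $V$. So for any functor $T$ from complexes (or augmented complexes) to complexes there is a \emph{product}
\begin{equation}\label{product}
\times:C(Z)\otimes T(V)\to T(C(Z)\otimes V),
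\end{equation}
natural in $Z$, $V$ and $T$. Since $P(k)=k$, we obtain in particular a map $\Delta:C(Z)\to P(C(Z))$. It sends a simplex $z$ to $\gamma(z)$. It lifts Ranicki's symmetric construction, and $\iota\Delta=id$.

Now let $k=\Z$. We say that $V$ is \emph{simply connected} if $\varepsilon$ is an isomorphism on homology in degrees $\leq1$. Represent such a $V$ by a free simplicial abelian group $A$, and let $Y(V)$ be the simplicial set $\varepsilon^{-1}(1)\subset A$. Maps $Z\to Y(V)$ are adjoint to augmented maps $C(Z)\to V$. Let $r:C(Y(V))\to V$ be adjoint to the identity.

\begin{lemma}\label{EM}
Let $V$ be simply connected and let $Y=Y(V)$. Then
\begin{enumerate}
\item $Y$ is simply connected, and $H_i(r)$ is onto for all $i$ and bijective for $i\leq3$;
\item $P(r)\Delta:C(Y)\to P(V)$ is an isomorphism on homology in degrees $\leq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $Y$ is a translate of $\bar A=\mathrm{Ker}(\varepsilon)$. Hence it is connected, and the composite $\pi_i(Y)\to H_i(Y)\to H_i(V)$ is an isomorphism for $i>0$. The Hurewicz homomorphism of a simply connected space is onto in degrees 2 and 3. This proves (1).

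The simplicial group $\bar A$ is homotopy equivalent to the reduced chains on a simply connected wedge of Moore spaces $Z$. Since the constructions are degreewise functors of $\bar A$, we may assume that $A=\Z[Z]$. Let $e$ be the base point, and write $\bar z=z-e$ and $a\cdot b=a\otimes b+b\otimes a$. The map $\theta$ kills $\gamma(e)$ and $\bar z\cdot\bar z'$, and sends both $\gamma(\bar z)$ and $e\cdot\bar z$ to $\bar z$. Its cokernel is therefore the constant group $\F$, and so its kernel represents $P(V)$. In each degree this kernel has the basis
\[
\gamma(e),\qquad \gamma(\bar z)+e\cdot\bar z,\qquad \bar z\cdot\bar z',
\]
where $z,z'\neq e$, and the pair $z,z'$ is unordered, with $z=z'$ allowed.

By the Dold--Thom theorem the map $SP^\infty Z\to Y$ which sends $z_1\cdots z_m$ to $e+\sum\bar z_i$ is a weak equivalence. The monoid ring of $SP^\infty Z$ is the polynomial ring on the elements $z-1$, and so is $\bigoplus_m\mathrm{Sym}^m(\bar A)$ as a simplicial group. The map to $\Gamma(A)$ sends $1$, $z-1$ and $(z-1)(z'-1)$ to the displayed basis. It kills the summands with $m\geq3$, since $\gamma$ is quadratic. As $\bar A$ is 1-connected, $\mathrm{Sym}^m(\bar A)$ is $(2m-1)$-connected, by Satz 12.1 of \cite{DP}. This proves (2).
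\end{proof}

If $C$ is a simply connected augmented $\Lambda$-complex (with $\pi$ acting trivially on $\Z$) let $G(C)=Y(C)\times_\pi E\pi$. By Lemma \ref{EM} we may identify $H_4(G(C);\Z^w)$ with $H_4(\pi;P(C))$. Hence there is a natural exact sequence
\begin{multline}\label{sequence}
H_5(\pi;N(C))\xrightarrow{\ \omega\ }H_6(\pi;\F)\xrightarrow{\ i\ }H_4(G(C);\Z^w)\\
\to H_4(\pi;N(C))\xrightarrow{\ \omega\ }H_5(\pi;\F).
\end{multline}

\section{realization and uniqueness}

In this section $k=\Z$. Our $PD_4$-complexes are finitely dominated. A $PD_4$-complex \emph{over} $(\pi,w)$ is one with a 2-connected map $c_X:X\to B\pi$ and a fundamental class $[X]\in H_4(X;\Z^w)$. Let $\mathcal P(\pi,w)$ be the set of these, up to homotopy equivalences over $B\pi$ which preserve the fundamental class. (Ordinary homotopy types are obtained by factoring out automorphisms of $(\pi,w)$ and the sign of $[X]$.) Let $\sigma(X)=(C(\wt X),\varphi_X)$, where $\varphi_X\in H_4Q(C(\wt X))$ is the image of $\Delta[X]$. Then $(\varphi_X)_0$ is cap product with $[X]$.

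A 4-dimensional Poincar\'e complex $(C,\varphi)$ is \emph{admissible} if $C$ has an augmentation for which it is simply connected, and $F(\varphi)$ is the nonzero element of
\[
H_4(\pi;C/2)\cong H^0(C;\F)=\F.
\]
The last condition says that the Wu class $v_0$ is 1. Since $\iota(\varphi)$ is Poincar\'e dual to $\varepsilon$, it is equivalent to $\theta(\varphi)=0$, and so $\sigma(X)$ is admissible. The augmentation is unique up to sign, and the sign is immaterial, as $-id_C$ preserves $\varphi$. Let $\mathcal A(\pi,w)$ be the set of admissible complexes, up to chain equivalences preserving $\varphi$. If $\pi$ has no element of order 2 then this is a set of homotopy types of symmetric Poincar\'e complexes, by Lemma \ref{sym}.

\begin{lemma}\label{pairs}
Let $C$ be a perfect, simply connected augmented $\Lambda$-complex, and let $t\in H_4(\pi;P(C))$ be a class whose image $\varphi\in H_4Q(C)$ is Poincar\'e. Then there are a $PD_4$-complex $X$ over $(\pi,w)$ and an augmented equivalence $h:C(\wt X)\to C$ such that $h_*\Delta[X]=t$. If $(X',h')$ is another such pair then $h'^{-1}h$ is induced by a homotopy equivalence $X\to X'$ which preserves the fundamental class.
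\end{lemma}

\begin{proof}
Let $G=G(C)$. Augmented maps $h:C(\wt X)\to C$ correspond to maps $j:X\to G$ over $B\pi$, and the condition on $h$ says that $j_*[X]=t$.

Let $u:C\to\Lambda[4]$ be Poincar\'e dual to $1\in H_0(C)$, and let $C_o$ be its fibre. Then $C_o^{4-*}$ is the cofibre of a map $\Lambda\to C$ which is onto on $H_0$. Hence $C_o$ is equivalent to a projective complex in degrees $\leq3$. It is also simply connected.

We first realize $C_o$. Let $K$ be the 2-skeleton of $G(C_o)$. By Lemma \ref{EM}, the cofibre of $C(\wt K)\to C_o$ has no homology in degrees $\leq2$, and its third homology module is $\pi_3(G(C_o),K)$. The cofibre is a projective complex of dimension $\leq3$, so this module is projective. We may make it free by wedging onto $K$ sufficiently many 2-spheres, mapped trivially. On attaching 3-cells along a basis we obtain a 3-complex $X_o$ with an augmented equivalence $C(\wt X_o)\to C_o$.

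Consider the resulting map $X_o\to G$. Comparing the homology sequences of $(\wt G,\wt X_o)$ and $(C,C_o)$, and using part (1) of Lemma \ref{EM}, we see that this map is 3-connected and that
\[
r_*:\pi_4(G,X_o)=H_4(\wt G,\wt X_o)\to H_4(\Lambda[4])=\Lambda
\]
is onto. Choose $e\in\pi_4(G,X_o)$ representing the image of $t$ in $H_4(G,X_o;\Z^w)=\Z^w\otimes_\Lambda\pi_4(G,X_o)$. Since $r_*t=\iota(\varphi)$ and $u(\iota(\varphi))=1$, we have $r_*e=1+a$, where $a$ maps to $0$ in $\Z^w$. Choose $e_0$ with $r_*e_0=1$, and replace $e$ by $e-ae_0$. This still represents the image of $t$, and now $r_*e=1$.

Attach a 4-cell to $X_o$ by means of $e$, to obtain $j:X\to G$. Its adjoint $h:C(\wt X)\to C$ is an equivalence. The image of $t$ in $H_4(G,X;\Z^w)$ is 0, so $t=j_*[X]$ for some class $[X]$. Cap product with $[X]$ corresponds to $\varphi_0$, and $X$ is finitely dominated, since $\pi$ is finitely presentable and $C$ is perfect \cite{Wa}. Thus $X$ is a $PD_4$-complex.

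Suppose that $j':X'\to G$ is another solution. It is 3-connected, by Lemma \ref{EM}. The only obstruction to deforming $j$ into $X'$ is the primary one, which lies in
\[
H^4(X;\pi_4(G,X'))\cong\Z^w\otimes_\Lambda\pi_4(G,X')\cong H_4(G,X';\Z^w).
\]
Under these isomorphisms it is the image of $j_*[X]$. This is 0, since $j_*[X]=j'_*[X']$. So there is a map $f:X\to X'$ with $h'f_*\simeq h$. It is a homotopy equivalence, by Whitehead's theorem, and $f_*[X]=[X']$, since $h_*[X]=r_*t=h'_*[X']$.
\end{proof}

If $(C,\varphi)$ is admissible then $\theta(\varphi)=0$ and $H_5(\pi;C/2)=0$, so $\varphi$ has a unique lift $\Phi\in H_4(\pi;N(C))$. Let $\omega(C,\varphi)=\omega(\Phi)\in H_5(\pi;\F)$.

\begin{theorem}\label{general}
Let $\pi$ be any finitely presentable group and $w:\pi\to\{\pm1\}$ a homomorphism. Then
\begin{enumerate}
\item the image of $\sigma:\mathcal P(\pi,w)\to\mathcal A(\pi,w)$ consists of the complexes such that $\omega(C,\varphi)=0$ in $H_5(\pi;\F)$;
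\item $H_6(\pi;\F)$ acts on $\mathcal P(\pi,w)$, and the orbits are the nonempty fibres of $\sigma$.
\end{enumerate}
In particular, if $H_5(\pi;\F)=H_6(\pi;\F)=0$ then $\sigma$ is a bijection.
\end{theorem}

\begin{proof}
Lemma \ref{pairs} identifies $\mathcal P(\pi,w)$ with the set of equivalence classes of pairs $(C,t)$. Let $x\in H_6(\pi;\F)$ act by $(C,t)\mapsto(C,t+i(x))$. This is well defined, since $i$ is natural. Both assertions now follow from the exactness of (\ref{sequence}).
\end{proof}

The realizations of $(C,\varphi)$ are homotopy finite if and only if $C$ is equivalent to a finite free complex \cite{Wa}.

\section{arf invariants and assembly}

In this section $k=\F$. Let $\mathbf L$ be the periodic quadratic $L$-spectrum of $\F$. Its odd homotopy groups are 0, and $\pi_{2i}\mathbf L=\Z/2$ is generated by the class $a_i$ of Arf invariant 1. Let $L_n(\Lambda)$ denote the projective quadratic $L$-groups. We shall consider the condition
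\begin{equation}\tag{A}
\textit{the assembly map } H_n(B\pi;\mathbf L)\to L_n(\F[\pi]) \textit{ is injective for all } n.
\end{equation}
If $\pi$ is torsion free the Farrell--Jones Conjecture with coefficients asserts that the composite of this map with $L_n\to L_n^{\langle-\infty\rangle}$ is bijective. Hence (A) holds for torsion free subgroups of hyperbolic groups and CAT(0) groups \cite{BL}, of virtually solvable groups \cite{Weg}, of lattices in virtually connected Lie groups \cite{KLR} and of mapping class groups \cite{BBe}.

Our aim is to show that (A) forces $\omega$ to vanish on all Poincar\'e complexes. Let $Q_j(C)=Q(C[-j])[2j]$, for $j\geq0$. The exact sequence $0\to\bigwedge^2A\to\Gamma(A)\to A\to0$ and the d\'ecalage equivalence $\bigwedge^2(V[1])\simeq\Gamma(V)[2]$ (Proposition I.4.3.2.1 of \cite{Il}) give fibre sequences
\[
Q_{j+1}(C)\to Q_j(C)\to C_\pi[j],
\]
in which the second map is $F$ when $j=0$. Thus the $Q_j$ are Poincar\'e structures with the same duality, in the sense of \cite{C1}, although we write them covariantly. Let $L_n(Q_j)$ be the cobordism group of Poincar\'e complexes $(C,\varphi)$ with $\varphi\in H_nQ_j(C)$. Shifting $C$ by $j$ identifies $L_n(Q_i)$ with $L_{n+2j}(Q_{i+j})$.

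The functor $(C\otimes_\Lambda C)_{h\Z/2}$ of quadratic structures maps compatibly to all the $Q_j$. Since $\Gamma$ preserves connectivity, the linear part of $Q_j$ takes $\Lambda$ to a complex with homology in degrees $\geq j$. By algebraic surgery (Corollary 1.2.12 of \cite{C3}) it follows that
\begin{equation}\label{range}
L_n(\Lambda)\to L_n(Q_j)\quad\text{is an isomorphism for } n\leq2j-3.
\end{equation}

Let $M$ be a closed smooth $p$-manifold with a map to $B\pi$, and let $\wt M$ be the induced cover. Applying (\ref{product}) to $Z=\wt M$ and the class $[M]$ takes $q$-dimensional Poincar\'e complexes and pairs over $\F$ to $(p+q)$-dimensional ones over $\Lambda$, for each kind of structure. We write $M\times-$ for this operation. On quadratic $L$-groups it is the usual product with the symmetric signature of $M$. By Thom's theorem every class in $H_p(\pi;\F)$ is represented by some such $M$.

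\begin{lemma}\label{boundary}
For each integer $n$ there is a homomorphism
\[
\partial:H_n(\pi;N(k))=H_n(\pi;\F)\oplus H_{n+1}(\pi;\F)\to L_{n-1}(Q_1)
\]
with the following properties:
\begin{enumerate}
\item its image is the kernel of $L_{n-1}(Q_1)\to L_{n-1}(Q_0)$;
\item if $C$ is a perfect augmented complex and the image of $\Phi\in H_n(\pi;N(C))$ in $H_nQ(C)$ is Poincar\'e then $\partial(\varepsilon_*\Phi)=0$;
\item $\partial(\mu,[M])$ is the image of $M\times a_{-1}$, for all $\mu$ and all $M^{n+1}\to B\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be perfect, let $\varphi$ be an $n$-cycle of $Q(C)$, and let $\partial C$ be the fibre of $\varphi_0:C^{n-*}\to C$. Then $\partial C\to C^{n-*}$ is canonically an $n$-dimensional Poincar\'e pair for $Q$. This construction is inverse to collapsing the boundary, and so gives all such pairs. This is Ranicki's algebraic Thom construction, which is valid and natural in any Poincar\'e category. (See \S2.4 of \cite{C1}.)

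A lift of the structure on $\partial C$ to $Q_1$ is a nullhomotopy of its image in $(\partial C)_\pi$. This image is the boundary of the cycle $F(\varphi)$ of $C_\pi$. Hence such a lift is the same as a lift of $F(\varphi)$ to $(C^{n-*})_\pi$. Now an $n$-cycle of $(C^{n-*})_\pi$ is a map $\varepsilon:C\to k$, and its image in $C_\pi$ is $\iota(\varphi)$. So the lift consists of an augmentation and a nullhomotopy of $\theta(\varphi)$. We conclude that \emph{an $n$-cycle $\Phi$ of $N(C)_\pi$, for a perfect augmented $C$, is the same as a Poincar\'e pair for $Q_0$ with a lift of its boundary to $Q_1$}. Let $\partial(C,\Phi)\in L_{n-1}(Q_1)$ be the class of this boundary.

We claim that $\partial(C,\Phi)=\partial(C',f_*\Phi)$ for each augmented map $f:C\to C'$ of perfect complexes. Cobordisms are the Poincar\'e objects in the category of diagrams $D_0\to D\leftarrow D_1$, with the structure $Q(D_0)\times_{Q(D)}Q(D_1)$. (See \S2.1 of \cite{C2}.) We repeat the argument above in this category, where the target of $F$ is $(D_0\times_DD_1)_\pi$. The diagram $C\to C'=C'$ has structure complex $Q(C)$ and pullback $C$. Its dual is $C^{n-*}=C^{n-*}\leftarrow C'^{\,n-*}$, with pullback $C'^{\,n-*}$. Hence the data needed for a $Q_1$-structure on its boundary are a cycle $\varphi$ of $Q(C)$, a map $\varepsilon':C'\to k$, and a nullhomotopy of $\theta(\varphi)$ for the augmentation $\varepsilon'f$. These are provided by $\Phi$, and they restrict to $\Phi$ and $f_*\Phi$ at the two ends. The boundary is the required cobordism.

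The module $k$ is the filtered colimit of the perfect $\Lambda$-complexes mapping to it, and $N(-)_\pi$ commutes with filtered colimits. Thus every element of $H_n(\pi;N(k))$ has the form $\varepsilon_*\Phi$, and any two representatives have a common image. By the claim, we may define $\partial(\varepsilon_*\Phi)=\partial(C,\Phi)$. This is additive, by taking direct sums. Property (1) holds since every pair arises from the construction, and (2) holds since then $\partial C\simeq0$.

By naturality of (\ref{product}), multiplication by $M$ commutes with collapsing the boundary of a pair, with $F$ and with contraction against the augmentation. So it preserves the correspondence above, and $\partial([M]\times c)=M\times\partial c$ for $c\in H_*N(k)$. It remains to find $\partial$ on the generators $c_0$ and $c_{-1}$ of $H_*N(k)$, for the trivial group. The class $c_0$ is represented by the Poincar\'e complex $(k,\gamma(1))$, so $\partial c_0=0$. The class $a_{-1}$ is represented by a quadratic structure on $A[-1]$, where $A=\F^2$. Since $H_{-2}\Gamma(A[-1])\cong\bigwedge^2A$ has just one nonzero element, this structure and the hyperbolic one have the same image there. So $a_{-1}$ maps to 0 in $L_{-2}(Q_0)$. It is nonzero in $L_{-2}(Q_1)$, by (\ref{range}), and so must be $\partial c_{-1}$, by property (1). This proves (3).
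\end{proof}

\begin{theorem}\label{vanish}
Suppose that $\pi$ satisfies {\rm(A)}. Let $C$ be a perfect augmented $\F[\pi]$-complex, and let $\Phi\in H_n(\pi;N(C))$ be a class whose image in $H_nQ(C)$ is Poincar\'e. Then $\omega(\Phi)=0$ in $H_{n+1}(\pi;\F)$.
\end{theorem}

\begin{proof}
Represent $\omega(\Phi)$ by an $(n+1)$-manifold $M_0$. By Lemma \ref{boundary}, $M_0\times a_{-1}$ has image 0 in $L_{n-1}(Q_1)$. The same lemma, shifted by $j$, shows that each element of the kernel of $L_{n-1}(Q_{j+1})\to L_{n-1}(Q_j)$ is the image of $M\times a_{j-1}$, for some $M$ of dimension $n+1-2j$. So we may choose inductively manifolds $M_j$ of these dimensions, possibly empty, such that for each $m\geq1$ the sum
\[
\sum_{0\leq j<m}M_j\times a_{j-1}\in L_{n-1}(\Lambda)
\]
has image 0 in $L_{n-1}(Q_m)$. If $m$ is large then the sum itself is 0, by (\ref{range}).

Each $M_j$ has a fundamental class in homology with coefficients in the symmetric $L$-spectrum of $\F$, which assembles to its symmetric signature, and assembly respects products. (See \S16 and Appendix B of \cite{Ra92}.) Multiplying by $a_{j-1}$ gives a class $z_j\in H_{n-1}(M_j;\mathbf L)$ which restricts to $a_{j-1}$ at each point and assembles to $M_j\times a_{j-1}$. By (A), the sum of the images of the $z_j$ in $H_{n-1}(B\pi;\mathbf L)$ is 0.

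The spectrum $\mathbf L$ is a sum of Eilenberg--Mac\,Lane spectra \cite{TW}. Projection onto the summand in degree $-2$ gives a natural homomorphism $H_{n-1}(-;\mathbf L)\to H_{n+1}(-;\F)$. This sends $z_0$ to the fundamental class of $M_0$, and sends $z_j$ to 0 if $j>0$, since then $\dim M_j<n+1$. Hence $\omega(\Phi)=0$.
\end{proof}

\section{the classification of $4$-manifolds}

We say that $PD_4$-complexes $X$ and $X'$ over $(\pi,w)$ are \emph{bordant} if there is a finitely dominated pair $(W,X\sqcup X')$ over $B\pi$ which satisfies 5-dimensional Poincar\'e--Lefschetz duality with coefficients $\F[\pi]$.

\begin{lemma}\label{glue}
Suppose that $\pi$ satisfies {\rm(A)}, and that $X$ and $X'$ are bordant. Let $h:C(\wt X)\to C$ and $h':C(\wt X')\to C$ be augmented equivalences over $\Z[\pi]$ such that $h'_*\Delta[X']-h_*\Delta[X]=i(x)$, where $x\in H_6(\pi;\F)$. Then $x=0$.
\end{lemma}

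\begin{proof}
Reduce all complexes {\it mod} 2. A cycle of $P(C)_\pi$ is a cycle of $N(C)_\pi$ with a nullhomotopy of its image under $\omega$. So the hypothesis gives a homotopy in $N(C)_\pi$ from $h_*\Delta[X]$ to $h'_*\Delta[X']$ whose image under $\omega$, when closed up by the two nullhomotopies, represents $x$. Since $h$ and $h'$ are equivalences, this homotopy makes
\[
C(\wt X)\to C\leftarrow C(\wt X')
\]
a Poincar\'e cobordism. The class $\Delta[W]$ makes $C(\wt X)\to C(\wt W)\leftarrow C(\wt X')$ a second Poincar\'e cobordism with the same ends. As $\Delta$ takes values in $P$, the two nullhomotopies extend over the second cobordism. The union of the cobordisms is therefore a perfect augmented complex $D$ with a class $\Phi\in H_5(\pi;N(D))$ which is Poincar\'e and has $\omega(\Phi)=x$. Hence $x=0$, by Theorem \ref{vanish}.
\end{proof}

\begin{lemma}\label{bordant}
Closed topological $4$-manifolds $M$ and $M'$ over $(\pi,w)$ such that $\sigma(M)=\sigma(M')$ are bordant.
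\end{lemma}

\begin{proof}
We have $c_{M*}[M]=\varepsilon_*\varphi_M=c_{M'*}[M']$ in $H_4(\pi;\Z^w)$ (ordinary group homology), and $\chi(M)=\chi(M')$. Oriented topological bordism is a homology theory. Its coefficient groups vanish in degrees 1, 2 and 3, and in degree 4 are generated by $\mathbb{CP}^2$ and the Chern manifold $*\mathbb{CP}^2\simeq\mathbb{CP}^2$. (See Chapters 9 and 10 of \cite{FQ}.) By the $w$-twisted Atiyah--Hirzebruch spectral sequence, $M\sqcup M'\sqcup V$ bounds a compact 5-manifold over $B\pi$, where each component of $V$ is homotopy equivalent to $\mathbb{CP}^2$. The Euler characteristic of a boundary is even, so $V$ has an even number of components. Joining them in pairs by mapping cylinders of homotopy equivalences gives a suitable $W$. The map to $B\pi$ extends, since these components are simply connected.
\end{proof}

\begin{theorem}\label{main}
Let $\pi$ be a finitely presentable group which satisfies {\rm(A)}, and let $w:\pi\to\{\pm1\}$ be a homomorphism. Then
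\begin{enumerate}
\item every admissible complex is realized by a $PD_4$-complex;
\item $H_6(\pi;\F)$ acts freely and transitively on each fibre of $\sigma$;
\item if $M$ and $M'$ are closed topological $4$-manifolds over $(\pi,w)$ then every augmented chain equivalence $h:C(\wt M)\to C(\wt M')$ such that $h_*\varphi_M=\varphi_{M'}$ is induced by a homotopy equivalence.
\end{enumerate}
\end{theorem}

\begin{proof}
The obstruction $\omega(C,\varphi)$ may be computed after reduction {\it mod} 2, and so is 0, by Theorem \ref{vanish}. Thus (1) follows from Theorem \ref{general}, as does transitivity in (2). If the realizations of $(C,t)$ and $(C,t+i(x))$ are homotopy equivalent over $B\pi$ then they are bordant, and so $x=0$, by Lemma \ref{glue}. Hence the action is free.

In (3) we have $\Delta[M']-h_*\Delta[M]=i(x)$ for some $x$, by the exactness of (\ref{sequence}). Lemmas \ref{glue} and \ref{bordant} show that $x=0$, and so Lemma \ref{pairs} applies.
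\end{proof}

\begin{cor}
Let $\pi$ be a torsion free group which satisfies the $L$-theoretic Farrell--Jones Conjecture for the ring $\F$, or has $H_6(\pi;\F)=0$. Then two closed $4$-manifolds over $(\pi,w)$ are homotopy equivalent over $(\pi,w)$ if and only if their symmetric Poincar\'e complexes are homotopy equivalent.\qed
\end{cor}

\begin{cor}
For each closed $4$-manifold $M$ with fundamental group $\Z^6$ there is exactly one other element $X$ of $\mathcal P(\Z^6,w_1(M))$ with the same symmetric Poincar\'e complex. The complex $X$ is homotopy finite, but is not homotopy equivalent to any closed manifold.\qed
\end{cor}

\section{the quadratic $2$-type}

In this section $k=\Z$. An \emph{isomorphism of quadratic $2$-types} is a homotopy equivalence of Postnikov stages $P_2(X)\simeq P_2(X')$ over $B\pi$ which preserves the $\Lambda$-valued intersection pairing on $\pi_2$. We may view $v_2(X)$ as a class in $H^2(P_2(X);\F)$.

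\begin{theorem}\label{twotype}
Let $\pi$ have one end and no element of order $2$, and let $X$ and $X'$ be $PD_4$-complexes over $(\pi,w)$ with an isomorphism of quadratic $2$-types. Suppose that either
\begin{enumerate}
\item $c_X$ factors up to homotopy through a $2$-complex, and the isomorphism preserves $v_2$; or
\item $\pi$ is a duality group of dimension $\geq4$, and $c_{X*}[X]=c_{X'*}[X']$.
\end{enumerate}
Then $\sigma(X)=\sigma(X')$. Hence $X\simeq X'$ if $H_6(\pi;\F)=0$, or if both are manifolds and $\pi$ satisfies {\rm(A)}.
\end{theorem}

\begin{proof}
Let $B(D,D')$ be the complex of sesquilinear pairings of $D$ and $D'$ into $\Lambda[4]$, let $S(D)=B(D,D)^{h\Z/2}$, and let $tr:B(D,D)\to S(D)$ be the transfer. We shall use two standard properties of quadratic functors. Firstly,
\[
(f+g)^*\psi=f^*\psi+g^*\psi+tr\,\psi_0(f-,g-).
\]
Secondly, if $D'\to D\to D''$ is a cofibre sequence and $H_0B(D'',D')=0$ then $H_0S(D'')\to H_0S(D)\to H_0S(D')$ is exact.

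Let $C=C(\wt X)$ and $\Pi=\pi_2(X)$. Since $\pi$ has one end there is a cofibre sequence $\Pi[2]\to C\to\Z$, and $C$ is determined by $P_2(X)$. So we may identify $C(\wt X')$ with $C$. By Lemma \ref{sym} and duality, $\varphi_X$ and $\varphi_{X'}$ correspond to nonsingular forms $\psi,\psi'\in H_0S(C)$. Their restrictions to $\Pi[2]$ are the intersection pairings. By admissibility, each restricts along the base point $\Lambda\to C$ to the nonzero element of $H_0S(\Lambda)=H^4(\Z/2;\Lambda)=\Z/2$. Thus $\delta=\psi'-\psi$ vanishes on $\Pi[2]$ and on the base point. We seek an equivalence $g$ with $g^*\psi=\psi'$.

(1) We may assume that $c_X$ factors through a finite 2-complex $K$ with one vertex. Let $\rho:C\to E$ be the induced map to the chain complex of the $\pi$-cover of $K$. Then $\rho_*\varphi_X=0$, since $H_4(K;\Z^w)=0$. As $E$ is 2-dimensional there is an augmented map $s:E\to C$, and $1-s\rho$ factors through $\Pi[2]$. Hence
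\[
\delta=\rho^*s^*\delta+tr\,\delta_0((1-s\rho)-,s\rho-).
\]
We show that $s^*\delta$ is a transfer. We have $H_0S(E_1[1])=0$, since $H^2(\Z/2;\Lambda)=0$ for the involution $a\mapsto-\bar a$. Applying the second property to the skeleta of $E$, we see that $s^*\delta$ vanishes on the 1-skeleton and is induced by a hermitean matrix $H$ on $E_2$. The diagonal of $H$ reduces to a cochain in $C^2(K;\F)$. Its value on a cycle $z$ is the difference of the two self-intersection numbers of $s(z)$, which is $\langle v_2(X')-v_2(X),s(z)\rangle=0$. So it is the coboundary of a 1-cochain. View this 1-cochain as a diagonal matrix on $E_1$ with entries 0 and 1, and subtract its pullback from $H$. This does not change the class in $H_0S(E)$. The diagonal entries of $H$ now have even augmentation, so have the form $a+\bar a$, and $H$ is a transfer.

Therefore $\delta$ is the transfer of a pairing $(x,y)\mapsto b(x)(\rho y)$, for some $b:C\to E^{4-*}$. Let $e:E^{4-*}\to C$ be the adjoint of $\rho$ with respect to $\psi$. Then $e^*\psi=\rho_*\varphi_X=0$, and so $g=1+eb$ satisfies $g^*\psi=\psi+\delta=\psi'$. Since $\psi'$ is nonsingular, $g$ gives a splitting $C\simeq C\oplus C'$, with $C'$ self-dual. As $H_i(C')=0$ for $i\leq1$, we have $C'\simeq J[2]$ for some finitely generated projective module $J$, whose class in $K_0(\Lambda)$ is 0. Then $\Lambda^m\oplus J\cong\Lambda^m$ for some $m$, so $J=0$, by Kaplansky's theorem \cite{Ka}. Thus $g$ is an equivalence.

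(2) Let $n$ be the dimension of $\pi$ and let $\mathcal D=\overline{H^n(\pi;\Lambda)}$, so that $\Z^{4-*}\simeq\mathcal D[4-n]$. Then $H_0B(\Z,\Pi[2])=0$, and so $\delta=\varepsilon^*\beta$ for some $\beta\in H_0S(\Z)$. This group is 0 if $n>4$, and embeds in $Hom_\Lambda(\Z,\mathcal D)$ if $n=4$. So we may assume that $n=4$ and that $\Z$ embeds in $\mathcal D$. Since $\mathbb Q[\pi]$ has global dimension at most 4, applying $Ext^4(-,\mathbb Q[\pi])$ gives an epimorphism $\mathbb Q\to\mathbb Q\otimes\mathcal D$. As $\mathcal D$ is torsion free and finitely generated over $\Lambda$, it follows that $\mathcal D\cong\Z$. Thus $B\pi$ is a $PD_4$-complex with orientation character $w$, and its form $U$ generates $H_0S(\Z)\cong\Z$.

Since $\delta$ vanishes on the base point and $U$ does not, $\beta=2mU$ for some $m$. Let $e,e':\Z\to C$ be the adjoints of $\varepsilon$ with respect to $\psi$ and $\psi'$. Then $\varepsilon e=\varepsilon e'=d$, the common degree of $c_X$ and $c_{X'}$, and $e^*\psi=dU$. We have $\psi_0^{-1}\psi_0'=1+2me\varepsilon$, so $e=(1+2me\varepsilon)e'$ and $d=(1+2md)d$. Hence $m=0$ or $d=0$. In either case $g=1+me\varepsilon$ is an equivalence and $g^*\psi=\psi'$.
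\end{proof}

The factorization in case (1) exists if $X$ is the double of a 2-handlebody, whatever the dimension of $\pi$. It exists for all $X$ if $c.d.\pi=2$, and so the hypothesis on 2-torsion in \cite{Hi} is not needed. However, these invariants cannot replace $\sigma$ in general.

\begin{theorem}
There are closed smooth spin $4$-manifolds $M$ and $M'$ with fundamental group $\Z\times(\Z^3*\Z^3)$ which have isomorphic quadratic $2$-types and have $c_{M*}[M]=c_{M'*}[M']$, but which are not homotopy equivalent.
\end{theorem}

\begin{proof}
Let $R=T^3\#T^3$, and let $\tau$ be the twist about the separating 2-sphere. Hendriks showed that such a twist is homotopic to the identity only if every prime summand on one side is $S^2\times S^1$ or has finite fundamental group \cite{He}. Thus $\tau\not\simeq id$. Let $M=S^1\times R$, and let $M'$ be the mapping torus of $\tau$.

The twist is the identity on the 2-skeleton of a suitable cell structure, and so it does not change the homotopy class of $R\to P_2(R)$. Hence $M$ and $M'$ both have Postnikov 2-stage $S^1\times P_2(R)$. Their intersection pairings are 0, since $\pi_2$ is carried by a fibre. Since $\tau$ is the identity on the two punctured tori it preserves all spin structures, and so both manifolds are spin. Each maps with degree 1 to both of the 4-tori $S^1\times T^3$, and these degrees detect $H_4(\pi;\Z)$.

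Rotation of $S^1$ is a homotopy from $id_M$ to itself whose track generates the centre of $\pi$. If $M'\simeq M$ then $M'$ has such a homotopy also. Its lift to the infinite cyclic cover $R\times\mathbb R$ is a homotopy from the identity to a generating covering transformation. This implies that $\tau\simeq id$, which is a contradiction.
\end{proof}

\section{some questions}

The following questions are not settled by our arguments.

\begin{enumerate}
\item Does Theorem \ref{vanish} hold for all torsion free groups? Some hypothesis is needed: if $\pi=\{1,g\}$ and $C=\F[\pi]$ then $\gamma(1)+1\cdot g$ is Poincar\'e and has $\omega\neq0$ in $H_1(\pi;\F)$.
\item When $\pi$ has 2-torsion, what are the stabilizers of the action in Theorem \ref{general}? Can $\omega$ be nonzero on an admissible complex?
\item For manifolds with torsion free fundamental group, is the homotopy type already determined by $C(\wt M)$ and the chain homotopy class of $-\cap[M]$?
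\end{enumerate}

\end{document}
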